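\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbb R}
\newcommand{\di}{\,\mathrm d}
\newcommand{\dist}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\let\phi\varphi

\begin{document}
\title{Continuity of scalar curvature under a lower Ricci bound\\ via heat kernels}
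\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that scalar curvature, viewed as a measure, is continuous under noncollapsed Gromov--Hausdorff convergence to a smooth manifold, assuming only a lower bound on the Ricci curvature. For a singular limit the same holds on the whole regular set, where the limit measure is read from the heat kernel of the limit space. When the limit has no singular points, this gives the trace of the second term in the B\'erard--Besson--Gallot expansion, uniformly along the sequence. At conical singularities the limit measure does depend on the sequence, so that Naber's conjectured energy identity fails there.
\end{abstract}

\tableofcontents

\section{Introduction}

A lower bound on the Ricci curvature makes several invariants of a Riemannian manifold continuous in the Gromov--Hausdorff (GH) topology. In the absence of collapse this is the case for the volume \cite{Co,CC2}, and for the spectrum and the heat kernel \cite{CC3,Ding}. Curvature involves two derivatives of the metric, and no such continuity is apparent for it. Without a Ricci bound, lower bounds on the scalar curvature survive $C^0$-convergence \cite{Gromov}, while upper bounds do not \cite{Lohkamp}. In this paper we show that a lower Ricci bound makes the scalar curvature itself weakly continuous.

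\subsection*{The second term of the embedding into $L^2$}

Let $p$ be the heat kernel of a closed manifold $(M^n,g)$ and let $g_t$ be the pull-back metric of the embedding $x\mapsto p(x,\cdot,t)\in L^2$. B\'erard, Besson and Gallot \cite{BBG} proved that
\begin{equation}\label{bbg}
\tilde g_t:=4(8\pi)^{n/2}t^{(n+2)/2}g_t=g-\frac{2t}3\Bigl(\Ric-\frac12\Scal\, g\Bigr)+O(t^2).
\end{equation}
Ambrosio, Honda, Portegies and Tewodrose \cite{AHPT} showed that the first term is stable: along a noncollapsed convergent sequence with a lower Ricci bound, $\tilde g_{t_j}$ converges to the metric of the limit for every choice of $t_j\downarrow0$. Honda and Zhu \cite{HZ} studied the divergence of the second term on $\mathrm{RCD}$ spaces. We ask whether the trace of the second term, $\frac{n-2}3\Scal$, is stable as well. It is convenient to work first with
\[
F(x,t):=(4\pi t)^{n/2}p(x,x,t)-1,
\]
which equals $\frac t6\Scal(x)+O(t^2)$ on a fixed smooth manifold.

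\subsection*{Our convergence results}

Let $n\ge3$. We consider complete manifolds with
\begin{equation}\label{seq}
(M_j^n,g_j,x_j)\xrightarrow{GH}(X,\dist,x),\qquad \Ric_j\ge-\kappa,\qquad \inf_j\vol_j(B_1(x_j))>0 .
\end{equation}
Measures converge weakly in a common ambient space, in duality with compactly supported continuous functions.

\begin{theorem}\label{A}
If $X$ in \eqref{seq} is a smooth Riemannian manifold $(M^n,g)$, then
\[
\Scal_j\,\vol_j\rightharpoonup\Scal_g\,\vol_g .
\]
\end{theorem}

Thus the Einstein--Hilbert functional is GH-continuous on closed $n$-manifolds with $\Ric\ge-\kappa$, and both upper and lower bounds on $\Scal$ pass to the limit. If $\Ric_j\ge K$ and the limit is a closed Einstein manifold with $\Ric=K$, then $\int|\Ric_j-Kg_j|\di\vol_j\to0$.

For a general limit let $\theta(x)=\lim_{r\downarrow0}\mathcal H^n(B_r(x))/(\omega_nr^n)$, so that $\mathcal R=\{\theta=1\}$ is the regular set. The set $U=\{\theta>1-\delta_0\}$, where $\delta_0=\delta_0(n)>0$ is small, is an open neighborhood of $\mathcal R$.

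\begin{theorem}\label{B}
There is a signed Radon measure $\mathbf S_X$ on $U$, concentrated on $\mathcal R$ and depending only on $(X,\dist)$, such that the following holds for every sequence \eqref{seq} and all $t_j\downarrow0$.
\begin{itemize}
\item[(1)] Each of the three sequences
\[
\Scal_j\,\vol_j,\qquad \frac6{t_j}F_{M_j}(\cdot,t_j)\,\vol_j,\qquad \frac6{t_j}F_X(\cdot,t_j)\,\mathcal H^n
\]
has locally bounded variation on $U$, and all its limit points restrict to $\mathbf S_X$ on $\mathcal R$.
\item[(2)] Suppose that $X$ is compact and $X=\mathcal R$. If $\phi_j\to\phi$ uniformly and $\sup_j\|\Delta\phi_j\|_\infty<\infty$, then
\[
\int_{M_j}\phi_j\,\frac{\tr\tilde g_{t_j}-n}{t_j}\di\vol_j\longrightarrow\frac{n-2}3\int_X\phi\di\mathbf S_X .
\]
The same is true with every $M_j$ replaced by $X$.
\end{itemize}
\end{theorem}

The measure $\mathbf S_X$ may be singular with respect to $\mathcal H^n$, as it is for the double of a Euclidean ball. The restriction to $\mathcal R$ cannot be removed, however small the cone deficit.

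\begin{theorem}\label{C}
Let $0<\theta<1$ and let $X=\R^{n-2}\times C_\theta$, where $C_\theta$ is the flat cone of angle $2\pi\theta$. For every
\[
m\in\bigl[\,4\pi(1-\theta),\ 2\pi(\theta^{-1}-\theta)\,\bigr]
\]
there is a sequence \eqref{seq} with $\Ric_j\ge-1/j$ such that $\Scal_j\vol_j$ converges to $m\mathcal H^{n-2}$ restricted to the singular axis.
\end{theorem}

\subsection*{Relation with earlier work}

The closest result is due to Lebedeva and Petrunin \cite{LP}. Building on \cite{Pet}, they proved weak convergence of the curvature tensor for noncollapsed sequences with a lower bound on the \emph{sectional} curvature. Under a lower Ricci bound, Naber's energy identity conjecture \cite[Sect.~2.3]{Naber} predicts that $\Scal_j\vol_j$ converges, and that its density on the top singular stratum is the Gauss--Bonnet value, which is $4\pi(1-\theta)$ in our normalization. Theorem~\ref{B} proves the convergence on the regular set, and Theorem~\ref{C} disproves the conjecture on the singular set.

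Earlier results under \eqref{seq} concern the size of the curvature. Jiang and Naber bounded $\Ric$ in $L^s$ for $s<1$ (see \cite{Naber}), and Jiang and Liu \cite{JL} bounded it in $L^1$ for K\"ahler metrics. We refer to \cite{JL} also for the examples of Hao--Zhu and Xu, which disprove Yau's integral bound without noncollapsing. Our proofs use the smooth approximating sequence, so they do not cover general noncollapsed $\mathrm{RCD}$ spaces, and they treat only the trace of the second term in \eqref{bbg}.

From Cheeger, Jiang and Naber \cite{CJN} we borrow the transformation theorem, the principle of sharp cone splitting, and the idea of proving that a splitting map stays nondegenerate along a neck (see also \cite{JN}). Here nondegeneracy has to be proved for arbitrarily small cone deficits, at most points with respect to the scalar curvature measure itself. The use of Gauss--Bonnet on level surfaces of harmonic maps goes back to \cite{CCT,Stern}.

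\subsection*{Plan of the paper}

Section~\ref{s2} recalls the facts we need on harmonic charts $u$ and their Gram matrices $G$. The core of the paper is Section~\ref{s3}, where we show that $\Scal$ is weakly close to $\frac12\Delta\tr G$, with a small relative error. Bochner's formula alone does not give this, because $G$ may be very degenerate on a set which carries most of the curvature. We prove that at most such points only two directions degenerate, and that Gauss--Bonnet accounts for those two. Section~\ref{s4} compares the heat kernel with the same quantity and proves Theorems~\ref{A} and~\ref{B}. The Appendix contains the proof of Theorem~\ref{C}.

\section{Preliminary notions}\label{s2}

Throughout, $(M^n,g)$ is complete and $\Ric\ge-\kappa$ with $\kappa>0$. For $B=B_r(x)$ we write $\lambda B=B_{\lambda r}(x)$. A \emph{sub-ball} of $B$ is a ball $B_s(y)$ with $\dist(x,y)+s\le r$. We call $B$ \emph{$\delta$-Euclidean} if $\kappa r^2\le\delta$ and $\vol(B)\ge(1-\delta)\omega_nr^n$.

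Positive constants $C,c$ depend only on $n$ and may change from line to line, and $\delta$ is always below a dimensional threshold. We write $\Psi(\delta_1,\dots,\delta_m)$ for a quantity which tends to $0$ with the $\delta_i$, at a rate depending only on $n$, and $\Psi=\Psi(\delta)$. Most estimates are stated for $r=1$ and used after scaling.

\subsection{Elliptic estimates}

On $\delta$-Euclidean balls we freely use the Sobolev and Poincar\'e inequalities, interior estimates for harmonic functions, and the cut-off functions with bounded gradient and Laplacian of \cite{CC1}. Put $\osc(f,B)=\fint_B|f-\fint_Bf|$.

\begin{lemma}\label{pot}
Let $B$ be $\delta$-Euclidean of radius $1$. Fix $\lambda\in(0,1)$ and $1\le q<n/(n-1)$, on which constants may depend. If $w\in H^{1,2}_0(\lambda B)$ and $\Delta w$ is a measure, then $\|w\|_{W^{1,q}}\le C|\Delta w|(\lambda B)$. For smooth $f$ and $\tau\le1/2$,
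\begin{align}
\|\nabla f\|_{L^q(\lambda B)}&\le C\osc(f,B)+C\|\Delta f\|_{L^1(B)},\label{w1q}\\
\osc(f,\tau B)&\le C\tau\osc(f,B)+C\tau^{-n}\|\Delta f\|_{L^1(B)}.\label{camp}
\end{align}
\end{lemma}
\begin{proof}
The first estimate follows by testing with truncations of $w$, and uses only the Sobolev inequality \cite{BG}. For the others, write $f$ on a slightly smaller ball as such a $w$ plus a harmonic function, and apply the gradient estimate to the latter.
\end{proof}

Set $\Ric^+=\Ric+2\kappa g\ge\kappa g$ and
\[
\mu:=\tr\Ric^+\vol=(\Scal+2n\kappa)\,\vol\ \ge\ \max\{n\kappa,|\Scal|\}\,\vol .
\]
For harmonic $f,f'$, Bochner's formula reads
\begin{equation}\label{boch}
\nu(f,f'):=\bigl(\langle\Hess f,\Hess f'\rangle+\Ric^+(\nabla f,\nabla f')\bigr)\vol=\bigl(\tfrac12\Delta+2\kappa\bigr)\langle\nabla f,\nabla f'\rangle\,\vol .
\end{equation}
This is a nonnegative bilinear form with values in measures. For a vector valued harmonic $f$ let $G_f=(\langle\nabla f^i,\nabla f^l\rangle)$ and $\nu_f=\sum_i\nu(f^i,f^i)$. Then, with $B$ and $\lambda$ as above,
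\begin{equation}\label{int}
|\Delta G_f|\,\vol\le C\nu_f,\qquad \sup_{\lambda B}|\nabla f|^2+\nu_f(\lambda B)\le C\|\nabla f\|_{L^1(B)}^2 .
\end{equation}
The measures $\mu$ and $\nu_f$ scale like $r^{n-2}$.

With $\rho_x=\dist(x,\cdot)^2/2$, we measure the failure of a ball to be conical by
\[
P(x,r):=r^{-n}\,|n\,\vol-\Delta\rho_x|\bigl(B_{4r/5}(x)\bigr)+\kappa r^2 .
\]
If $B_{9r/10}(x)$ is $\delta$-Euclidean and $\tau\le1/2$, then
\begin{equation}\label{pinch}
\sum_{k\ge0}P(x,\tau^kr)\le C\delta .
\end{equation}
Indeed, $(n+C\kappa\rho_x)\vol-\Delta\rho_x$ is a nonnegative measure by Laplacian comparison. For a.e.\ $s$ its mass in $B_s(x)$ is $-s^{n+1}\frac{\mathrm d}{\mathrm ds}\bigl(s^{-n}\vol(B_s(x))\bigr)+O(\kappa s^{n+2})$. Now integrate against $s^{-n-1}\di s$ on $(0,9r/10)$.

\subsection{Harmonic charts}

Let $u$ be harmonic with values in $\R^n$ and let $G=G_u$. If the mean $G_B$ of $G$ on $B=B_r(x)$ is invertible, we set
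\[
u_B:=G_B^{-1/2}(u-u(x)),\qquad a(B):=\fint_B|G_{u_B}-I|+\kappa r^2 .
\]

\begin{definition}
The pair $(B,u)$ is \emph{$\delta$-flat} if $u$ is a harmonic diffeomorphism of a neighborhood of $\overline B$ onto its image, and every sub-ball $B'$ of $B$ is $\delta$-Euclidean with $a(B')\le\delta$. It is \emph{normalized} if $r=1$ and $u=u_B$. In that case we write $a=a(B)$, $H=G-I$ and $J=\sqrt{\det G}$.
\end{definition}

The next statement collects the almost rigidity results of \cite{Co,CC1} and the transformation and canonical Reifenberg theorems \cite[Th.~7.2 and 7.10]{CJN}.

\begin{theorem}\label{charts}
If $4B$ is $\delta$-Euclidean, there is a harmonic $u:2B\to\R^n$ with $a(2B)\le\Psi$. If $2B$ is $\delta$-Euclidean and $u$ is harmonic on $2B$ with $a(2B)\le\delta$, then $(B,u)$ is $\Psi$-flat. For a normalized $\delta$-flat pair, $u$ is a $\Psi$-GH approximation from $\frac34B$ to the Euclidean ball $B_{3/4}$.
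\end{theorem}

For a $\delta$-flat pair and a sub-ball $B'$ whose radius is a fixed fraction of that of $B$, the definitions give
\begin{equation}\label{comp}
a(B')+|G_B^{-1/2}G_{B'}G_B^{-1/2}-I|\le Ca(B).
\end{equation}
Let $\Gamma(y)$ be the norm at $y$ of the Hessian of the map $G(y)^{-1/2}u$. It is unchanged by linear changes of $u$. From now on $q=2n/(2n-1)$.

\begin{lemma}\label{apriori}
For a normalized $\delta$-flat pair one has $|\nabla u|\le C$ on $\frac34B$, and
\[
\nu_u(\tfrac34B)+\|H\|_{W^{1,q}(\frac34B)}+\|\Gamma\|_{L^q(\frac34B)}\le Ca,\qquad \int_{\frac34B}|H|^2\le Ca^q .
\]
\end{lemma}
\begin{proof}
The gradient bound is \eqref{int}. Integrating \eqref{boch} against a cut-off function, and using $\Delta G=\Delta H$, gives $\nu_u(\frac9{10}B)\le Ca$. Then \eqref{w1q} and the Poincar\'e inequality bound $H$ in $W^{1,q_1}$ by $Ca$ for some $q_1>q$. This also gives the last estimate.

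The Koszul formula gives $\Gamma\le C(1+|G^{-1}|)^{3/2}|\nabla H|$, so it remains to bound $G^{-1}$ in $L^m$ for a large fixed $m$. Let $\varrho$ be the $GL(n)$-invariant distance on positive matrices, and let $\beta<\infty$ be the supremum of $\fint_{B'}\varrho(G,G_{B'})$ over sub-balls. The function $\varrho(G,G_{B'})$ has mean oscillation at most $2\beta$ on sub-balls of $B'$. By the John--Nirenberg inequality \cite{Buckley} its $L^2$-mean on $B'$ is at most $C\beta$. It is also at most $C\sqrt\delta$ outside a set of relative measure $\sqrt\delta$. Hence $\beta\le C\sqrt\delta+C\delta^{1/4}\beta$, so $\beta\le C\sqrt\delta$. The John--Nirenberg inequality now gives $\fint_B\exp(c\varrho(G,I)/\sqrt\delta)\le C$.
\end{proof}

Let $\psi$ be smooth on $\R^n$, with $\psi(u)$ compactly supported in the chart. Harmonicity gives $\int G\,\partial\psi(u)\di\vol=0$, and a change of variables gives $\int J\,\partial\psi(u)\di\vol=0$. Thus
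\begin{equation}\label{gauge}
\int E\,\partial\psi(u)\di\vol=0,\qquad E:=G-JI=H-\tfrac12(\tr H)I+O(|H|^2).
\end{equation}

\section{Linearization of the scalar curvature via blow-up}\label{s3}

The purpose of this section is to prove the following estimate.

\begin{theorem}\label{main}
Let $(B,u)$ be a normalized $\delta$-flat pair. Then $\mu(\frac12B)\le Ca$, and every $1$-Lipschitz $\phi$ vanishing outside $\frac14B$ satisfies
\[
\Bigl|\int\phi\,\bigl(\Scal-\tfrac12\Delta\tr G\bigr)\di\vol\Bigr|\le\Psi\int|\phi|\di\mu+Ca^{1+c}.
\]
\end{theorem}

We argue by induction on the scale. Let $\eps_0=\eps_0(n)\in(0,1)$ be the constant chosen in Lemma~\ref{split}. We say that a ball $B$ of radius $r$ \emph{satisfies} (H) if
\begin{equation}\tag{H}
\Bigl|\int\phi\di(\mu-\nu_{u_B})\Bigr|\le\eps_0\,a(B)\,r^{n-1}\Lip\phi\qquad\text{whenever $\phi$ vanishes outside $\tfrac14B$.}
\end{equation}
A $\delta$-flat pair is \emph{admissible} if all its sub-balls satisfy (H). If (H) holds for all sub-balls of $B$ of radius at most $r/2$, then a covering argument with \eqref{comp} and Lemma~\ref{apriori} gives
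\begin{equation}\label{upper}
\mu(\tfrac12B)\le Ca(B)\,r^{n-2},
\end{equation}
with $C$ independent of $\eps_0$.

\subsection{Blow-up of the Gram matrix}

Consider a sequence of normalized $\delta$-flat pairs with $\delta\to0$. By Lemma~\ref{apriori} and the Rellich theorem on varying spaces \cite{Honda}, a subsequence satisfies, on $B_{3/4}\subset\R^n$,
\[
H/a\to h\ \text{ strongly in }L^1_{\rm loc},\qquad \kappa/a\to k\in[0,1],\qquad \bigl(\nu(u^i,u^l)/a\bigr)_{i,l}\rightharpoonup\mathsf R .
\]
Here $\mathsf R$ is a measure with values in nonnegative matrices and mass at most $C$, and $\|h\|_{L^1}\le C$. We pass to the limit in \eqref{boch}, using $\Delta(\psi(u))=G:\partial^2\psi(u)$, and in \eqref{gauge}. This gives
\begin{equation}\label{lin}
\mathsf R=\tfrac12\Delta h+2kI,\qquad \dv h=\tfrac12\nabla\tr h,\qquad \dv\mathsf R=\tfrac12\nabla\tr\mathsf R .
\end{equation}
It follows that
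\begin{equation}\label{mono}
\tr\mathsf R(B_s(y))\le Cs^{n-2}\qquad\text{for }y\in B_{1/2},\ s\le1/8 .
\end{equation}
To see this we may mollify. The tensor $T=\frac12(\tr\mathsf R)I-\mathsf R$ is divergence free, so with $e$ the unit normal,
\[
\frac{n-2}2\int_{B_s(y)}\tr\mathsf R=\int_{B_s(y)}\tr T=s\int_{\partial B_s(y)}T(e,e)\le\frac s2\int_{\partial B_s(y)}\tr\mathsf R .
\]
Hence $s^{2-n}\tr\mathsf R(B_s(y))$ is nondecreasing.

The next lemma replaces a harmonic function of small energy by a linear function of $u$.

\begin{lemma}\label{replace}
Let $(B,u)$ be normalized and $\delta$-flat. Let $f$ be harmonic on $\frac12B$ with $\fint_{\frac12B}|\nabla f|^2=1$ and $\nu_f(\frac12B)\le\omega a$, where $\omega\le1$. Then $\xi:=\fint_{\frac38B}\langle\nabla f,\nabla u\rangle\in\R^n$ satisfies
\[
\bigl||\xi|-1\bigr|\le\Psi,\qquad \nu_{\xi\cdot u}(\tfrac14B)\le C(\omega+\delta)a .
\]
\end{lemma}
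\begin{proof}
Put $b=\sqrt{\omega a}+a$. On $\frac38B$ the gradients of $f$ and $u$ are bounded and their Hessians have $L^1$-norm at most $Cb$. So $\langle\nabla f,\nabla u\rangle-\xi$ has $L^1$-norm at most $Cb$ there. With $z=f-\xi\cdot u$, the same is true of $\langle\nabla z,\nabla u\rangle=\langle\nabla f,\nabla u\rangle-\xi-H\xi$. This vector controls $|\nabla z|$ where $|H|\le1/2$, and the remaining set has volume at most $Ca$. Therefore $\|\nabla z\|_{L^1(\frac38B)}\le Cb$, and \eqref{int} gives $\nu_z(\frac14B)\le Cb^2$. This proves the second claim. The first follows because, by the Poincar\'e inequality, $|\nabla f|$ is $\Psi$-close to $1$ in $L^2(\frac12B)$.
\end{proof}

\subsection{Active balls}

We call $B$ \emph{active} if $a(\tau B)\ge\frac12a(B)$. The constant $\tau=\tau(n)<10^{-3}$ is fixed by the next lemma, and is small enough that $C\tau\le1/2$ in \eqref{camp}. On an active ball there is curvature in at least two directions.

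\begin{lemma}\label{rank}
If $\tau$ is small, every active normalized $\delta$-flat pair satisfies:
\begin{itemize}
\item[(1)] $\sum_{i=1}^{n-1}\nu_{\xi_i\cdot u}(\frac1{100}B)\ge ca$ for all orthonormal $\xi_1,\dots,\xi_{n-1}$;
\item[(2)] $\nu_f(\frac12B)\ge ca$ for every harmonic $f:\frac12B\to\R^{n-1}$ with $\fint_{\frac12B}G_f\ge\frac12I$.
\end{itemize}
\end{lemma}
\begin{proof}
If (1) fails, there is a blow-up of active pairs with $\mathsf R=(\tr\mathsf R)\,e\otimes e$ on $B_{1/100}$, for a fixed unit vector $e$. The last equation in \eqref{lin} then forces $\tr\mathsf R$ to be constant there. So $\Delta h$ is a bounded constant and $h$ is $C$-Lipschitz on $B_{1/200}$, with $C$ independent of $\tau$. Thus
\[
\tfrac12\le\lim a(\tau B)/a=\osc(h,B_\tau)+k\tau^2\le C\tau ,
\]
which is false for small $\tau$. For (2), orthonormalize $f$ in the mean, apply Lemma~\ref{replace} to its unit linear combinations, and use (1).
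\end{proof}

\begin{lemma}[Sharp splitting]\label{split}
If $\eps_0$ is small, every active admissible normalized pair satisfies
\begin{equation}\label{lower}
\mu(\tfrac1{50}B)\ge ca ,
\end{equation}
and there is a harmonic $f:\frac12B\to\R^{n-2}$ with
\[
\fint_{\frac12B}G_f=I,\qquad\fint_{\frac12B}|G_f-I|\le\Psi,\qquad \nu_f(\tfrac12B)\le\frac Ca\int_{\frac1{50}B}P(x,1)\di\mu(x).
\]
\end{lemma}
\begin{proof}
The bound \eqref{lower} follows from Lemma~\ref{rank}(1) and (H). Let $L\subset\R^n$ be an affine subspace of dimension at most $n-3$, and fix a small $s>0$. By (H) and \eqref{mono},
\[
\mu\bigl(\{x\in\tfrac1{50}B:\operatorname{dist}(u(x),L)\le s\}\bigr)\le(Cs+C\eps_0/s+\Psi)\,a .
\]
Choose first $s$ and then $\eps_0$ so that this is less than $\frac12\mu(\frac1{50}B)$. Let $\bar P\le C\delta$ be the $\mu$-mean of $P(\cdot,1)$ on $\frac1{50}B$. By Chebyshev's inequality we can successively pick $x_0,\dots,x_{n-2}\in\frac1{50}B$ with $P(x_i,1)\le2\bar P$, and with $u(x_i)$ at distance at least $s$ from the affine span of the previous images.

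For $\rho=\rho_{x_i}$, solve $\Delta b_i=n$ on $\frac34B$ with $w:=b_i-\rho\in H_0^{1,2}(\frac34B)$. Then $|w|\le C$ and $|\Delta w|(\frac34B)\le2\bar P$. So $\int|\nabla w|^2\le C\bar P$, and $\|w\|_{W^{1,1}}\le C\bar P$ by Lemma~\ref{pot}. Consequently the function
\[
|\nabla b_i|^2-2b_i=2\langle\nabla\rho,\nabla w\rangle+|\nabla w|^2-2w
\]
has $L^1$-norm at most $C\bar P$. Its Laplacian is $2|\Hess b_i-g|^2+2\Ric(\nabla b_i,\nabla b_i)$. Integrating against a cut-off function and using $\kappa\le\bar P$, we get
\[
\int_{\frac12B}|\Hess b_i-g|^2+\Ric^+(\nabla b_i,\nabla b_i)\le C\bar P .
\]
Hence the harmonic map $f=(b_0-b_i)_{i=1}^{n-2}$ has $\nu_f(\frac12B)\le C\bar P$. As $\delta\to0$ its components converge, strongly in $H^{1,2}$ on $\frac12B$, to affine functions whose gradients are the limits of $u(x_i)-u(x_0)$. These vectors are uniformly independent, so a bounded linear change normalizes $f$. Finally use \eqref{lower}.
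\end{proof}

\subsection{The behavior of a splitting map at small scales}

Let $(B,u)$ be normalized and $\delta$-flat. For $x\in\frac13B$ and $k\ge1$ put
\[
r_k=\tau^k,\qquad B^k(x)=B_{r_k}(x),\qquad a_k(x)=a(B^k(x)),\qquad D_k(x)=\sum_{l=1}^ka_l(x).
\]
We also set $B^0(x)=B$ and $a_0(x)=a$. We say that $k$ is active at $x$ if $B^k(x)$ is active. We have $a_{k+1}\le\frac12a_k$ if $k$ is not active, and $a_{k+1}\le Ca_k$ always. Therefore, for every interval $\mathcal I$ of positive integers,
\begin{equation}\label{act}
\sum_{k\in\mathcal I}a_k(x)\le2\delta+C\sum_{k\in\mathcal I\text{ active}}a_k(x).
\end{equation}
If $\dist(x,y)\le2r_k$, then $a_l(y)\le Ca_{l-1}(x)$ for $l\le k$ by \eqref{comp}, and so
\begin{equation}\label{depth}
1+D_k(y)\le C(1+D_k(x)).
\end{equation}
For a harmonic map $f$ on $B^l(x)$ let $e_l(f)=r_l^{2-n}\nu_f(B^l(x))$. Summing \eqref{camp} over scales and using \eqref{int}, we obtain for $l\le i\le l'$
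\begin{equation}\label{drift}
\osc(G_f,B^i(x))+\Bigl|\fint_{B^i(x)}G_f-\fint_{B^l(x)}G_f\Bigr|\le C\osc(G_f,B^l(x))+C\sum_{m=l}^{l'}e_m(f).
\end{equation}

The following proposition is the main step.

\begin{proposition}[Nondegeneracy]\label{nondeg}
Let $(B,u)$ be admissible and normalized. Suppose that $v=(u^1,\dots,u^{n-2})$ satisfies $\nu_v(\frac14B)\le\omega a$. Then, outside a subset of $\frac17B$ of $\mu$-measure at most $\Psi(\delta,\omega)a$, the points $x\in\frac17B$ satisfy
\[
\sup_{k\ge1}\Bigl|\fint_{B^k(x)}G_v-I\Bigr|\le\Psi(\delta,\omega).
\]
\end{proposition}
\begin{proof}
We may assume that $\omega$ is small.

\emph{Step 1: a cost for each active scale.} For each $k\ge1$ choose a maximal $r_k/50$-separated set $Z_k$ among the points of $\frac17B$ at which $k$ is active. To each such point $x$ assign measurably a point $z=z_k(x)\in Z_k$ with $\dist(x,z)<r_k/50$. Then $a_k(x)\le2a_{k+1}(x)\le Ca_k(z)$. Let $f_{z,k}$ be the map given by Lemma~\ref{split} on $\frac12B^k(z)$, and define
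\[
c_k(x)=\sum_{l>k,\ D_l(x)\le16(1+D_k(x))}e_l(f_{z,k}),\qquad c_0(x)=\sum_{l\ge1,\ D_l(x)\le16}e_l(v).
\]
By \eqref{upper}, $r_l^{2-n}\mu(B^l(y))\le Ca_{l-1}(y)$. If $l$ occurs in $c_k(x)$ and $y\in B^l(x)$, then $D_l(y)\le C(1+D_k(z))$ by \eqref{depth}. Fubini's theorem therefore gives
\[
\int_{\{z_k(x)=z\}}c_k\di\mu\le C(1+D_k(z))\,\nu_{f_{z,k}}\bigl(\tfrac12B^k(z)\bigr)\le C\,\frac{1+D_k(z)}{a_k(z)}\int_{\frac1{50}B^k(z)}P(\cdot,r_k)\di\mu .
\]
In the same way $\int c_0\di\mu\le C\omega a$. For fixed $k$ the balls $\frac1{50}B^k(z)$ have bounded overlap. Summing over $z$ and $k$, and using \eqref{pinch} and \eqref{upper}, we find
\[
\int_{\frac17B}\Bigl(c_0+\sum_{k\text{ active}}\frac{a_k\,c_k}{1+D_k}\Bigr)\di\mu\le C(\omega+\delta)a .
\]
Outside a set of measure $C\zeta a$, where $\zeta=(\omega+\delta)^{1/2}$, the integrand is at most $\zeta$. We fix such a point $x$ and omit it from the notation.

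\emph{Step 2: a chain of splitting maps.} If $D_\infty\le16$, the claim follows from \eqref{drift} applied to $v$. Otherwise let $m\le\infty$ be the supremum of the integers $j$ with $2^j<D_\infty$. For $1\le j\le m$ let $\mathcal I_j=\{k:2^{j-1}\le D_k<2^j\}$. By \eqref{act}, the sum of the $a_k$ over active $k\in\mathcal I_j$ is at least $c2^j$. Choose an active $k_j\in\mathcal I_j$ minimizing $c_k$, and put
\[
f_j=f_{z_{k_j}(x),k_j},\quad\gamma_j=c_{k_j},\qquad f_0=v,\quad\gamma_0=c_0,\quad k_0=0 .
\]
Then $\sum_j\gamma_j\le C\zeta$. Call $\{l>k_j:D_l\le2^{j+3}\}$ the \emph{range} of $f_j$. The sum of the $e_l(f_j)$ over the range is at most $\gamma_j$. So by \eqref{drift},
\begin{equation}\label{range}
\fint_{B^l}|G_{f_j}-I|\le\Psi(\delta,\omega)\qquad\text{for $l$ in the range of $f_j$.}
\end{equation}

For $1\le j<m$ the block $\mathcal I_{j+1}$ lies in the ranges of both $f_{j-1}$ and $f_j$. It therefore contains an active $l_j$ with
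\[
e_{l_j}(f_{j-1})+e_{l_j}(f_j)\le C\epsilon_j^2\,a_{l_j},\qquad\epsilon_j:=2^{-j/2}\zeta^{1/2}.
\]
In particular $\osc(G_{f_j},B^{l_j})\le C\epsilon_j$ by the Poincar\'e inequality.

Write $f_{j-1}=A_jf_j+w_j$, where $A_j$ is a constant matrix and the gradients of the components of $w_j$ are orthogonal in $L^2(\frac12B^{l_j})$ to those of $f_j$. By \eqref{range}, $|A_j|\le C$. Let $w$ be a component of $w_j$ and $s^2=\fint_{\frac12B^{l_j}}|\nabla w|^2$. If $s>0$, then Lemma~\ref{rank}(2) applies to $(f_j,w/s)$ and gives $c\le C\epsilon_j^2(1+s^{-2})$. Hence $s\le C\epsilon_j$, and by \eqref{int}
\begin{equation}\label{junction}
\sup_{B^{l_j+1}}|\nabla w_j|\le C\epsilon_j .
\end{equation}

\emph{Step 3: following a function along the chain.} Fix a unit vector $\xi_0\in\R^{n-2}$ and put $\xi_j=A_j^T\xi_{j-1}$. Let $N_j(l)$ be the $L^2$-mean of $|\nabla(\xi_j\cdot f_j)|$ on $B^l$. By \eqref{range}, $N_j(l)$ is between $|\xi_j|/2$ and $2|\xi_j|$ on the range of $f_j$. For $j\ge1$ and $l>l_j$ in that range, \eqref{junction} and \eqref{drift} give
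\[
N_j(l_j+1)=(1+O(\epsilon_j))\,N_{j-1}(l_j+1),\qquad N_j(l)=(1+O(\epsilon_j+\gamma_j))\,N_j(l_j+1).
\]
Since $\sum_j(\epsilon_j+\gamma_j)\le C\zeta^{1/2}$, we conclude that $|N_j(l)-1|\le\Psi(\delta,\omega)$ and $|\xi_j|\le C$, uniformly in $j$ and in such $l$. Moreover
\[
\xi_0\cdot v-\xi_j\cdot f_j=\sum_{i\le j}\xi_{i-1}\cdot w_i
\]
has gradient at most $C\zeta^{1/2}$ on $B^l$. Every $l\ge1$ is either in the range of $f_0$, or is larger than $l_j$ and in the range of $f_j$ for some $1\le j<m$. So the $L^2$-mean of $|\nabla(\xi_0\cdot v)|$ on every $B^l$ is $\Psi(\delta,\omega)$-close to $1$.
\end{proof}

\subsection{Gauss--Bonnet along the level surfaces}

For coordinates $u$, let $v=(u^1,\dots,u^{n-2})$ and $J_v=\sqrt{\det G_v}$.

\begin{lemma}\label{gb}
There is a vector field $Z$, whose components in the coordinates $u$ are linear in $\partial G$ with coefficients depending smoothly on $G$, such that $|Z|\le CJ_v\Gamma$ and
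\[
|J_v\Scal-\dv Z|\le C|\Hess v|^2\qquad\text{where }|G_v-I|\le1/2 .
\]
\end{lemma}
\begin{proof}
Let $e_1,\dots,e_n$ be the Gram--Schmidt frame of $\nabla u^1,\dots,\nabla u^n$, and let Greek indices run from $1$ to $n-2$. The frame is unchanged by constant triangular changes of $u$ with positive diagonal, so $|\nabla e_i|\le C\Gamma$. Where $|G_v-I|\le1/2$ we also have $|\nabla e_\alpha|+|\nabla J_v|\le C|\Hess v|$. Start from
\[
\Scal=2\sum_\alpha\Ric(e_\alpha,e_\alpha)-\sum_{\alpha\ne\beta}\sec(e_\alpha,e_\beta)+2\sec(e_{n-1},e_n).
\]
With $\varpi=\langle\nabla e_n,e_{n-1}\rangle$, the following hold modulo $O(|\Hess v|^2)$:
\begin{align*}
\Ric(e_\alpha,e_\alpha)&\equiv\dv\bigl(\nabla_{e_\alpha}e_\alpha-(\dv e_\alpha)e_\alpha\bigr),\\
\sec(e_\alpha,e_\beta)&\equiv\dv\bigl(\langle\nabla_{e_\beta}e_\beta,e_\alpha\rangle e_\alpha-\langle\nabla_{e_\alpha}e_\beta,e_\alpha\rangle e_\beta\bigr),\\
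\sec(e_{n-1},e_n)&\equiv\mathrm d\varpi(e_{n-1},e_n).
\end{align*}
In the last line the error consists of products $\langle\nabla e_n,\nabla e_{n-1}\rangle$, and these involve only components along the $e_\alpha$. After multiplying the first two lines by $J_v$, we can move $J_v$ inside the divergence with the same error. For the third, $\mathrm du^1\wedge\dots\wedge\mathrm du^{n-2}$ is closed, which gives the exact identity
\[
J_v\,\mathrm d\varpi(e_{n-1},e_n)=\dv\bigl(J_v\varpi(e_n)e_{n-1}-J_v\varpi(e_{n-1})e_n\bigr).
\]
Let $Z$ be the corresponding combination of these vector fields.
\end{proof}

The lemma does not use harmonicity. Applying it to $G=I+sh$ on $\R^n$ and letting $s\to0$, we see that the linear part $Z_0(h)$ of $Z$ at $G=I$ satisfies
\begin{equation}\label{z0}
\dv Z_0(h)=\Delta\tr h-\dv\dv h ,
\end{equation}
the right hand side being the linearized scalar curvature.

\begin{proposition}\label{neck}
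Under the assumptions of Proposition~\ref{nondeg}, every $1$-Lipschitz $\phi$ vanishing outside $\frac19B$ satisfies $|\int\phi\di(\mu-\nu_u)|\le\Psi(\delta,\omega)a$.
\end{proposition}
\begin{proof}
Take a sequence with $\delta,\omega\to0$, and its blow-up. The measures $\mu/a$ and $\nu_u/a$ are bounded on $\frac12B$. So it suffices to prove that $a^{-1}\int\phi\di\mu\to\int\psi\di\tr\mathsf R$ for $\phi=\psi(u)$ with $\psi\in C_c^\infty(B_{1/8})$.

Fix $\eta\in(0,1/4)$ and let $\Omega=\operatorname{supp}\phi\cap\{|G_v-I|\ge2\eta\}$. For $y\in\Omega$, the mean $W_k$ of $G_v$ on $B^k(y)$ satisfies
\[
W_1=I+o(1),\qquad |W_{k+1}-W_k|\le Ca_k(y),\qquad W_k\to G_v(y).
\]
By \eqref{act} there is an active $k$ with $|W_k-I|>\eta$. For $x\in\frac1{50}B^k(y)$, the mean of $G_v$ on $B^{k+1}(x)$ is $C\delta$-close to $W_k$. Hence the whole ball $\frac1{50}B^k(y)$ lies in the exceptional set of Proposition~\ref{nondeg}.

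By Vitali's lemma we can select finitely many of the balls $B^k(y)$, say $B_i$ with radii $s_i$, such that the $\frac1{50}B_i$ are disjoint and the $\frac1{10}B_i$ cover $\Omega$. By \eqref{lower} and Proposition~\ref{nondeg},
\[
\sum_ia(B_i)s_i^{n-2}\le C\sum_i\mu(\tfrac1{50}B_i)=o(a).
\]
Choose $\chi$ with values in $[0,1]$, equal to $0$ on $\bigcup\frac1{10}B_i$ and to $1$ outside $\bigcup\frac19B_i$, with $|\nabla\chi|\le C\sum s_i^{-1}1_{\frac19B_i}$. By \eqref{upper} and Lemma~\ref{apriori} on the balls $B_i$,
\[
\int(1-\chi)\di\mu+\int\bigl(|\nabla\chi|+1-\chi\bigr)\Gamma\di\vol=o(a).
\]
On the support of $\phi\chi$ we have $|J_v-1|\le C\eta$. Testing Lemma~\ref{gb} with $\phi\chi$, and using $\nu_v(\frac14B)=o(a)$, we get
\[
\int\phi\Scal\di\vol=-\int\langle\nabla\phi,Z\rangle\di\vol+O(\eta a)+o(a).
\]
In the last integral we may replace $Z$ by its linear part. Where $|H|\le\eta$ this costs $O(\eta a)$. The remaining set has volume $o(1)$, so there it costs $o(a)$ by the $L^q$ bounds of Lemma~\ref{apriori}. Letting $\eta\downarrow0$ and using \eqref{z0} and \eqref{lin}, we conclude that
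\[
\frac1a\int\phi\Scal\di\vol\longrightarrow\frac12\int\tr h\,\Delta\psi .
\]
Adding the constant $2n\kappa/a\to2nk$ to the integrand $\Scal/a$ gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{Step 1: the inductive step.} Let $(B,u)$ be normalized and $\delta$-flat, and assume (H) for all sub-balls of radius at most $1/2$. Put $\sigma=\mu+\nu_u$. We claim that, for $\phi$ as in the theorem,
\begin{equation}\label{step}
\Bigl|\int\phi\di(\mu-\nu_u)\Bigr|\le\Psi\,\sigma(\tfrac12B)+Ca^{1+c}.
\end{equation}
Let $\eta=\omega=\delta^{1/3}$ and $\Pi_k(x)=r_k^{2-n}\int_{\frac1{50}B^k(x)}P(\cdot,r_k)\di\mu$. Split $\frac14B$ into three sets:
\begin{itemize}
\item $X_1$, the points with $D_\infty\le\eta$;
\item $X_2$, the other points having an active $k$ with $D_k\le\eta$ and $\Pi_k\le\omega a_k^2$;
\item $X_3$, the rest.
\end{itemize}

On $X_1$ we have $|H|\le C\eta$ by \eqref{comp}. There
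\[
|\mu-\nu_u|\le|H|\mu+|\Hess u|^2\vol\le C\eta\mu+C|\nabla H|^2\vol .
\]
Test each entry of $\Delta H$ with its own entry of $H$, truncated at level $C\eta$ and multiplied by a cut-off function. This gives
\[
\int_{X_1}|\nabla H|^2\le C\eta\,\nu_u(\tfrac12B)+C\int_{\frac12B}|H||\nabla H|\le C\eta\,\nu_u(\tfrac12B)+Ca^{1+1/(2n)} ,
\]
by H\"older's inequality and Lemma~\ref{apriori}, since the conjugate exponent of $q$ is $2n$ and $H$ is bounded. So $|\mu-\nu_u|(X_1)$ is bounded by the right hand side of \eqref{step}.

On $X_3$, \eqref{act} gives $c\eta\le\omega^{-1}\sum_{k\text{ active}}\Pi_k/a_k$. If $\dist(x,y)<r_k/50$, then $\sigma(\frac1{50}B^k(y))\le Ca_k(x)r_k^{n-2}$. This follows from \eqref{upper} and Lemma~\ref{apriori} on $B^k(x)$, because the mean of $G$ on that ball is at most $CI$. By Fubini's theorem and \eqref{pinch},
\[
\sigma(X_3)\le\frac C{\eta\omega}\int_{\frac13B}\sum_{k\ge1}P(y,r_k)\di\mu(y)\le C\delta^{1/3}\mu(\tfrac12B).
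\]

Among the balls $B^k(x)$ in the definition of $X_2$, select $B_1,B_2,\dots$ with nonincreasing radii $s_i$, such that the $\frac1{50}B_i$ are disjoint and the $\frac1{10}B_i$ cover $X_2$. By \eqref{lower}, $\sum a(B_i)s_i^{n-2}\le C\mu(\frac12B)$. Take $C/s_i$-Lipschitz functions $0\le\chi_i\le1$, equal to $1$ on $\frac1{10}B_i$ and to $0$ outside $\frac19B_i$, and set
\[
\phi_i=\phi\,\chi_i\prod_{l<i}(1-\chi_l).
\]
The balls of each radius $r_k$ have bounded overlap and the $r_k$ decay geometrically, so $\Lip\phi_i\le C/s_i$. The remainder $\phi-\sum\phi_i$ is bounded by $1$ and vanishes outside $X_1\cup X_3$.

By Lemmas~\ref{split} and~\ref{replace}, a rotation of $u_{B_i}$ satisfies the assumptions of Proposition~\ref{neck} on $B_i$, with $C\omega$ in place of $\omega$. Also $|\nu_u-\nu_{u_{B_i}}|\le C\eta\,\nu_{u_{B_i}}$, because $D_k\le\eta$. Hence $|\int\phi_i\di(\mu-\nu_u)|\le\Psi a(B_i)s_i^{n-2}$. Summing over $i$ proves \eqref{step}.

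\emph{Step 2: the induction.} By \eqref{upper} and Lemma~\ref{apriori}, $\sigma(\frac12B)\le Ca$. So for small $\delta$, \eqref{step} implies (H) for $B$. It remains to check (H) for all sufficiently small sub-balls $B'$ of a fixed $\delta$-flat pair. Here we may use constants $C'$ depending on $M,u,\kappa$. If $B'$ has radius $r$, smoothness gives
\[
\kappa r^2\le a(B')\le C'r,\qquad \sup_{B'}\bigl(|G_{u_{B'}}-I|+r|\nabla G_{u_{B'}}|\bigr)\le C'(a(B')+r^2)\le C'a(B').
\]
The pointwise bound used on $X_1$ then yields $|\mu-\nu_{u_{B'}}|(B')\le C'r\,a(B')r^{n-2}$, which implies (H) for small $r$. Doubling the radius finitely many times, we conclude that every $\delta$-flat pair is admissible. Thus \eqref{upper} and \eqref{step} always hold.

\emph{Step 3: localization.} Decompose $\phi$ by a partition of unity at scale $s=a^\gamma/10$, with $\gamma=\gamma(n)$ small, and apply \eqref{step} to each piece. On sub-balls of radius $s$, both $a(\cdot)$ and the change of normalization are at most $Cs^{-n}a$. We obtain
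\[
\Bigl|\int\phi\di(\mu-\nu_u)\Bigr|\le\Psi\int_{\frac12B}(|\phi|+s)\di\sigma+Cs^{-C}a^{1+c}\le\Psi\int|\phi|\di\sigma+Ca^{1+c'} .
\]
Applied to $|\phi|$, this allows us to replace $\sigma$ by $\mu$ on the right. Finally, by \eqref{boch},
\[
\mu-\nu_u=(\Scal-\tfrac12\Delta\tr G-2\kappa\tr H)\vol,
\]
and $\kappa\int_B|H|\le Ca^2$.\qed

\section{Quantitative convergence for the heat kernel}\label{s4}

\subsection{Linearization at one scale}

Let $\mathsf p_s$ be the Euclidean heat kernel and define the radial kernel
\[
K_t=\int_0^1\varsigma\,\mathsf p_\varsigma\di b,\qquad\varsigma=t\,b(1-b),\qquad\text{so that }\int_{\R^n}K_t=\frac t6 .
\]
For smooth perturbations of a flat metric, $K_t*\Scal$ is the known first order term of $F$ \cite{BV}. We need this formula with an error controlled by $a$. Let $(F^0,K^0)$ be the value of $(F,K_t)$ at $t=1$, and let $(F^1,K^1)$ be its $t$-derivative at $t=1$. Both $K^0$ and $K^1$ have integral $1/6$.

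\begin{lemma}\label{heat}
Let $R$ be large and $A=e^{-R}$. Let $(B_R(o),u)$ be $\delta$-flat with $a(B_R(o))\le CA$. Then for $i=0,1$
\[
\int_{B_1(o)}\Bigl|F^i(x)-\int_{B_{R/4}(o)}K^i(\dist(x,z))\Scal(z)\di z\Bigr|\di x\le\Psi(\delta,R^{-1})\int_{B_R(o)}e^{-\dist(o,z)}\di\mu(z)+CA^{1+c},
\]
where $\mathrm dx$ and $\mathrm dz$ denote $\vol$.
\end{lemma}
\begin{proof}
Take $u=u_{B_R(o)}$. We absorb powers of $R$ into small powers of $A^{-1}$. For $y\in B_{R/25}(o)$ and $0<s\le3$, let $Q_s(z)=\mathsf p_s(u(z)-u(y))$, multiplied by a smooth cut-off function of $u(z)/R$ which is $1$ on $B_{1/10}$ and supported in $B_{1/8}$. Terms in which the cut-off is differentiated, or in which it is removed, are $O(e^{-cR^2})=O(A^3)$, and we omit them. Derivatives $\partial$ and the Euclidean Laplacian $\Delta_0$ refer to the coordinates $u$.

We use the Gaussian bounds for $p$, $\nabla p$ and $\partial_t^mp$ \cite{LY,Davies}. By \eqref{comp} and Theorem~\ref{charts}, with $d=\dist(y,z)$,
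\[
c\min\{d,d^{1+C\delta}\}\le|u(z)-u(y)|\le Cd .
\]
Hence, for $l,m\le2$, the integral of $d^l|\partial^mQ_s|$ in either $y$ or $z$ is at most $Cs^{(l-m)/2-1/8}$.

\emph{Step 1: a Duhamel formula.} Let $x\in B_1(o)$ and $0<t\le3$. Write $p_s=p(x,\cdot,s)$, $\dot p_s=\partial_sp_s$ and $\mathsf j=J-1$. Differentiate $\int p_{t-s}Q_sJ$ for $s\in(0,t/2)$ and $\int p_{t-s}Q_s$ for $s\in(t/2,t)$. Using $\Delta Q_s=G:\partial^2Q_s$ and \eqref{gauge}, we get
\begin{equation}\label{duh}
\begin{split}
p_t(y)-Q_t(x)={}&\int_{t/2}^t\!\int p_{t-s}\,H:\partial^2Q_s\di z\di s+\int\mathsf j\,p_{t/2}Q_{t/2}\di z\\
&+\int_0^{t/2}\!\!\int\Bigl(\mathsf j\,Q_s\,\dot p_{t-s}+\bigl(p_{t-s}-p_{t-s}(y)\bigr)E:\partial^2Q_s\Bigr)\di z\di s .
\end{split}
\end{equation}
Note that $|E|+|\mathsf j|\le C|H|\le C$. The times with $s<\eps t$ or $s>(1-\eps)t$ contribute at most $Ct^{-C}\eps^{1/4}$. The other terms contribute at most $C(\eps t)^{-C}R^nA$. Choosing $\eps$ to be a small power of $A$, we obtain
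\begin{equation}\label{crude}
|p_t(y)-Q_t(x)|\le Ct^{-C}A^c .
\end{equation}
By interpolation with the second time derivative, the same holds for the first time derivative, with a smaller $c$.

\emph{Step 2: the diagonal.} Now let $y=x$, $t\in[1,2]$ and $\eps=A^\gamma$, with $\gamma=\gamma(n)$ small. Write $\approx$ for equality up to $O(A^{1+c})$ in $L^1(B_1(o),\mathrm dx)$. After integration in $x$, the times outside $[\eps t,(1-\eps)t]$ contribute at most $C\eps^{1/4}R^nA$ to \eqref{duh}. In the other terms we replace $p$ by $Q$, which by \eqref{crude} costs $C\eps^{-C}A^cR^nA$. Since $H=E+\mathsf jI$, and the term with $p_{t-s}(y)$ vanishes by \eqref{gauge},
\begin{equation}\label{diag}
\mathsf p_t(0)F\approx\int_{\eps t}^{(1-\eps)t}\!\!\int Q_{t-s}\,E:\partial^2Q_s\di z\di s+\int\mathsf j\Bigl(Q_{t/2}^2+2\int_{\eps t}^{t/2}Q_s\,\partial_tQ_{t-s}\di s\Bigr)\di z .
\end{equation}
With $s=bt$ and $\varsigma=tb(1-b)$, Gaussians satisfy
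\begin{gather*}
Q_sQ_{t-s}=\mathsf p_t(0)Q_\varsigma,\qquad
\partial Q_s\otimes\partial Q_{t-s}=\frac{\mathsf p_t(0)}t\Bigl(\varsigma\,\partial^2Q_\varsigma+\frac12Q_\varsigma I\Bigr),\\
Q_s\,\partial_tQ_{t-s}=\mathsf p_t(0)\Bigl(b^2\Delta_0Q_\varsigma-\frac n{2t}Q_\varsigma\Bigr).
\end{gather*}
Moreover $\tr E=(2-n)\mathsf j+O(|H|^2)$, and $\int|H|^2\le CR^nA^q$. By \eqref{gauge}, the first term in \eqref{diag} is therefore
\[
\approx\mathsf p_t(0)\,(n-2)\int\mathsf j\int_\eps^{1/2}Q_\varsigma\di b\di z .
\]
In the second term we write $Q_{t/2}^2/\mathsf p_t(0)$ as the value of $2bQ_\varsigma$ at $b=1/2$, that is, as
\[
2\eps Q_{t\eps(1-\eps)}+2\int_\eps^{1/2}\bigl(Q_\varsigma+tb(1-2b)\Delta_0Q_\varsigma\bigr)\di b .
\]
The first summand is negligible. The undifferentiated terms $Q_\varsigma$ have coefficients $n-2$, $-n$ and $2$, so they cancel. We are left with
\[
F(x,t)\approx\int\mathsf j\,\Delta_0K_t^\eps\di z,\qquad K_t^\eps:=\int_\eps^{1-\eps}\varsigma\,Q_\varsigma\di b .
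\]
Both sides are bounded in $C^m([1,2];L^1)$ by constants $C(m)$. By interpolation with a large fixed $m$, their $t$-derivatives also agree up to $O(A^{1+c})$, with a smaller $c$.

\emph{Step 3: from $H$ to $\Scal$.} Let $K^{i,\eps}$ be the value ($i=0$) or the $t$-derivative ($i=1$) of $K_t^\eps$ at $t=1$. Replacing $\mathsf j$ by $\frac12\tr H$ and $\Delta_0$ by $\Delta$ costs $C\eps^{-C}\int|H|^2$. So $F^i\approx\frac12\int K^{i,\eps}\Delta\tr G$. The function $K^{i,\eps}$ is $C\eps^{-C}$-Lipschitz. Thus, for small $\gamma$, Theorem~\ref{main} gives
\[
\Bigl|\int K^{i,\eps}\bigl(\tfrac12\Delta\tr G-\Scal\bigr)\di z\Bigr|\le\Psi\int|K^{i,\eps}|\di\mu+CA^{1+c}.
\]
It remains to observe that, for $z\in B_{R/4}(o)$,
\[
\int_{B_1(o)}\bigl|K^{i,\eps}(z)-K^i(\dist(x,z))\bigr|\di x\le\Psi(\delta,R^{-1})\,e^{-\dist(o,z)} .
\]
Indeed, both kernels have Gaussian tails, and the range $\varsigma<\varsigma_0$ contributes at most $C\varsigma_0^c$. On balls of any fixed radius about $o$, the quantity $|u(z)-u(x)|-\dist(x,z)$ tends to $0$ as $\delta\to0$ and $R\to\infty$.
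\end{proof}

\subsection{The behavior as $t\downarrow0$}

To sum the errors $A^{1+c}$ we choose the best chart at each scale. Let $\mathfrak a(x,r)$ be the infimum of $a(B_{2r}(x))$ over harmonic maps $B_{2r}(x)\to\R^n$, and let $\mathfrak d(x,r)=r^{2-n}\mu(B_r(x))$. If $B_{8r}(x)$ is $\delta$-Euclidean, Theorems~\ref{charts} and~\ref{main} give $\mathfrak a(x,r)+\mathfrak d(x,r)\le\Psi$. Furthermore, a nearly optimal map gives a $\Psi$-flat pair on $B_r(x)$ with $a\le C\mathfrak a(x,r)$.

\begin{lemma}\label{decay}
For each $\gamma\in(0,2)$ there are $\vartheta\in(0,1/100)$, $\delta>0$ and $C$, depending on $n$ and $\gamma$, such that whenever $B_{8r}(x)$ is $\delta$-Euclidean,
\[
\mathfrak a(x,\vartheta r)\le\vartheta^\gamma\mathfrak a(x,r)+C\mathfrak d(x,r).
\]
\end{lemma}
\begin{proof}
Let $r=1$ and use a nearly optimal chart $u$. We always have $\mathfrak a(x,\vartheta)\le C(\vartheta)a$. So if the claim fails for a given $\vartheta$, it fails along a sequence with $\delta\to0$ and $\mu(B)/a\to0$. In the blow-up $k=0$, and $\tr\mathsf R=0$ on $B_{1/4}$ by Theorem~\ref{main}. Hence $h$ is harmonic there.

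Let $h_1$ be the linear term of its Taylor series at $0$, and let $Y$ be the quadratic vector field with $\partial Y+\partial Y^T=-h_1$. Taking the trace and the divergence of this identity, and using $\dv h_1=\frac12\nabla\tr h_1$, we find $\Delta_0Y=0$. So $\Delta(aY(u))=aH:\partial^2Y$, which is $o(a)$ in $L^2$. We can therefore correct $u+aY(u)$ to a harmonic map on $\frac12B$, by a term which is $o(a)$ in $H^{1,2}$.

The Gram matrix of this map is $I+H-ah_1(u)+o(a)$ in $L^1$. Since $|h-h(0)-h_1|\le C|y|^2$ for $|y|\le1/8$, we obtain $\mathfrak a(x,\vartheta)\le(C\vartheta^2+o(1))\mathfrak a(x,1)$. This is a contradiction for small $\vartheta$.
\end{proof}

\begin{theorem}\label{quant}
Let $B_{100}(o)$ be $\delta$-Euclidean, and let $\phi$ be $1$-Lipschitz and vanish outside $B_1(o)$. Let $s_t$ be either $6F(\cdot,t)/t$ or $6\partial_tF(\cdot,t)$. Then for $t\le t_0(n,\kappa,\delta)$
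\[
\Bigl|\int\phi\,(s_t-\Scal)\di\vol\Bigr|\le\Psi\int|\phi|\di\mu+Ct^c,\qquad\int|\phi\,s_t|\di\vol\le C .
\]
\end{theorem}
\begin{proof}
Write the exponent in Lemma~\ref{heat} as $1+2c_1$. Fix $\gamma<2<\gamma'<3$ with $\gamma'<\gamma(1+c_1)$. Let $\{o_l\}$ be a maximal $\sqrt t$-separated subset of $B_1(o)$. Partition $B_1(o)$ into Borel sets $V_l\subset B_{\sqrt t}(o_l)$, and put $w_l=t^{n/2}\sup_{V_l}|\phi|$. For $\sqrt t\le r\le1$, volume comparison gives
\[
\sum_lw_l\,\mathfrak d(o_l,r)\le Cr^2\Bigl(\int|\phi|\di\mu+r\Bigr).
\]
Iterating Lemma~\ref{decay}, and using H\"older's inequality and $\mathfrak d\le\Psi$, we have
\[
\mathfrak a(x,r)^{1+c_1}\le Cr^{\gamma'}+\Psi\sum_{m\ge1,\ \vartheta^{-m}r\le1}\vartheta^{\gamma'm}\,\mathfrak d(x,\vartheta^{-m}r).
\]
Since $2<\gamma'<3$, these two estimates combine to
\begin{equation}\label{sum}
\sum_lw_l\,\mathfrak a(o_l,r)^{1+c_1}\le Cr^{\gamma'}+\Psi r^2\int|\phi|\di\mu .
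\end{equation}

Let $R_l+1$ be the first positive integer $R$ with $\mathfrak a(o_l,R\sqrt t)>e^{-R}$. From $\kappa t\le\mathfrak a\le\Psi$ we get $R_l^{-1}\le\Psi$ and $R_l\le|\log(\kappa t)|+1$. After scaling by $t^{-1/2}$, Lemma~\ref{heat} applies at $o_l$ with $R=R_l$ and $A_l=e^{-R_l}$. By the choice of $R_l$,
\[
A_l^{1+2c_1}\le C\sum_{1\le R\le|\log(\kappa t)|+2}e^{-c_1R}\,\mathfrak a(o_l,R\sqrt t)^{1+c_1}.
\]
So \eqref{sum} yields $t^{-1}\sum_lw_lA_l^{1+2c_1}\le Ct^c+\Psi\int|\phi|\di\mu$. The other error terms in Lemma~\ref{heat} add up to at most $\Psi\int|\phi|\di\mu+C\sqrt t$.

Up to these errors, $\int\phi s_t\di\vol$ equals $\int\phi_t\Scal\di\vol$, where
\[
\phi_t(z)=6t^{-n/2}\sum_{l:\ \dist(z,o_l)<R_l\sqrt t/4}\ \int_{V_l}\phi(x)K^i\bigl(\dist(x,z)/\sqrt t\bigr)\di x .
\]
The kernel $6K^i$ has integral $1$ and Gaussian decay, and the volumes of balls are $\Psi$-close to Euclidean. Hence $|\phi_t-\phi|\le\Psi|\phi|+C\sqrt t$. As $\mu(B_2(o))\le C$, the first claim follows. The second follows in the same way, with absolute values inside the integrals.
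\end{proof}

\subsection{Behavior with respect to the GH-convergence}

\begin{proof}[Proof of Theorem~\ref{B}]
Fix $\kappa>0$ valid for all the sequences being compared. Let $\delta=2\delta_0$ be below all the thresholds above. By volume convergence \cite{CC2}, each $x\in U$ has a radius $r>0$ such that the balls of radius $100r$ about points of $M_j$ converging to $x$ are $\delta$-Euclidean for large $j$. If $x\in\mathcal R$, this holds for every $\delta>0$, with $r$ depending on $\delta$.

Theorems~\ref{main} and~\ref{quant} show that $\mu_j$, $\Scal_j\vol_j$ and $s_{t_j}\vol_j$ are locally bounded on $U$. Along any subsequence we may extract limits $\mu_\infty$, $\mathbf S$ and $\mathbf s$. By Theorem~\ref{quant}, for every $\eps>0$ each point of $\mathcal R$ has a neighborhood on which $|\mathbf s-\mathbf S|\le\eps\mu_\infty$ as measures. Therefore $\mathbf s=\mathbf S$ on $\mathcal R$.

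For fixed $t$ the heat kernels converge locally uniformly to that of $X$ \cite{Ding}. So do their time derivatives, by the uniform bounds on the second ones. We may thus let $j\to\infty$ first in Theorem~\ref{quant}. It follows that the measures $s_t^X\mathcal H^n$ are locally bounded on $U$, and that \emph{every} limit point of them as $t\downarrow0$ agrees on $\mathcal R$ with \emph{every} limit point $\mathbf S$, for every approximating sequence. The former depend only on $X$. So all these restrictions to $\mathcal R$ are one measure $\mathbf S_X$, and (1) follows, for both choices of $s_t$.

For (2), let $\phi^i$ be orthonormal eigenfunctions with eigenvalues $\lambda_i$, and let $s=2t$. On $M_j$ and on $X$ one has \cite{AHPT}
\[
\tr g_t=\sum_ie^{-\lambda_is}|\nabla\phi^i|^2=\bigl(\tfrac12\Delta-\partial_s\bigr)\bigl[p(x,x,s)\bigr].
\]
Since $\tilde g_t=2s(4\pi s)^{n/2}g_t$, this becomes
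\[
\frac{\tr\tilde g_t-n}t=2\Delta F(\cdot,s)+\frac{2n}sF(\cdot,s)-4\,\partial_sF(\cdot,s).
\]
Tested with $\phi_j$, the first term is $2\int F\Delta\phi_j=O(t_j)$. The other two converge to $\frac{2n-4}6\int\phi\di\mathbf S_X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Here $\mathcal R=X$, and $6F_X(\cdot,t)/t\to\Scal_g$ locally uniformly. So $\mathbf S_X=\Scal_g\vol_g$, and Theorem~\ref{B}(1) gives the claim.
\end{proof}

\section{Appendix: failure of the energy identity}

We prove Theorem~\ref{C} with a doubly warped product. The mechanism is that the axis is longer in the approximating manifolds than in the limit. Fix $\beta\in[0,1]$ and consider on $\R^2\times\R\times\R^{n-3}$ the metric
\[
g=\mathrm dr^2+f(r)^2\mathrm d\vartheta^2+h(r)^2\mathrm dx^2+g_{\R^{n-3}},\qquad h=(f'/\theta)^\beta .
\]
For small $\rho>0$, take a smooth $\chi\ge0$ which is $0$ on $[0,\rho]$, nondecreasing on $[\rho,2\rho]$, equal to $1$ on $[2\rho,1/2]$, independent of $\rho$ on $[1/2,\infty)$, and $0$ on $[1,\infty)$. Let $f$ solve
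\[
ff''=-\eps\,\theta^\beta\chi\,(f')^{1-\beta},\qquad f(r)=r\ \text{ on }[0,\rho].
\]
As long as $f'\ge\theta$ we have $f''\le-\eps\theta\chi/r$. For $\eps=0$ we have $f'\equiv1$. By continuity there is $\eps\le C(\theta)/|\log\rho|$ with $f'(1)=\theta$, and we fix such an $\eps$. The metric is then smooth and complete, and $fh'=-\beta\eps\chi$.

In the orthonormal frame the Ricci tensor is diagonal, with entries
\begin{align*}
\Ric_{xx}&=-\frac{(fh')'}{fh}=\frac{\beta\eps\chi'}{fh},\\
\Ric_{\vartheta\vartheta}&=-\frac{f''}f-\frac{f'h'}{fh}=-(1+\beta)\frac{f''}f,\\
\Ric_{rr}&=-\frac{f''}f-\frac{h''}h=-(1-\beta)\frac{f''}f+\Ric_{xx},
\end{align*}
and zero in the remaining directions. Since $f''\le0$, and $\chi'<0$ only on $[1/2,1]$, we get $\Ric\ge-C(\theta)\eps$.

Let $\rho\to0$, so that $\eps\to0$. Then $f\to\theta r$ and $h\to1$, smoothly on compact subsets of $\{r>0\}$, while $\theta r\le f\le r$ and $1\le h\le1/\theta$. So the manifolds converge without collapse to $\R^{n-2}\times C_\theta$, and their curvature tends to $0$ away from the axis. Per unit of $(n-2)$-volume of the limit axis, the total scalar curvature is
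\[
2\pi\int_0^\infty\Scal\,fh\di r=4\pi\int_0^\infty\bigl(-f''h+\beta\eps\chi'\bigr)\di r=4\pi\int_\theta^1\Bigl(\frac s\theta\Bigr)^\beta\di s .
\]
As $\beta$ runs over $[0,1]$, this takes all values from $4\pi(1-\theta)$ to $2\pi(\theta^{-1}-\theta)$.\qed

\begin{remark}
On $C_\theta$ one has $\frac6t\int F(\cdot,t)=2\pi(\theta^{-1}-\theta)$ \cite{Cheeger}. So the heat kernel of the limit sees the upper endpoint in Theorem~\ref{C}, while Gauss--Bonnet gives the lower one. We do not know whether values outside this interval can occur.
\end{remark}

\end{document}
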